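\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\DeclareMathOperator{\sys}{sys}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The Critical Rate of Slow Divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheung and Eskin proved that a Teichm\"uller geodesic has a uniquely ergodic vertical foliation if its shortest saddle connection decays no faster than $t^{-\eps/2}$, for some small $\eps>0$. We show that the best value of $\eps$ is $3/2$ in genus two and $6/5$ in genus three. In genus $g$ it exceeds $1$ by an amount of order $2^{-g}$, which we determine up to a factor of $3/2$. The examples showing sharpness answer a question of Chaika and Trevi\~no.
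\end{abstract}
\maketitle

\section{Introduction}
Let $q$ be a holomorphic quadratic differential of area one on a closed Riemann surface $X$ of genus $g\ge2$. It determines a flat metric with cone points at the zeroes of $q$, and a vertical foliation $\cF_v$. We ask how fast the associated Teichm\"uller geodesic must degenerate if $\cF_v$ is not uniquely ergodic. By Masur's criterion \cite{Ma}, it must at least leave every compact set.

\textbf{The critical exponent.}
Write $X_t$ for the flat surface obtained from $X$ by multiplying horizontal lengths by $e^{t/2}$ and vertical lengths by $e^{-t/2}$. We denote by $\ell(X_t)$ the minimal length of a saddle connection and by $\sys(X_t)\ge\ell(X_t)$ the minimal length of an essential closed curve, and we put $d(t)=-2\log\ell(X_t)$. Cheung and Eskin \cite{CE} showed that for some $\eps>0$ the condition
\begin{equation}\label{eq:slow}
  d(t)\le\eps\log t+C\qquad(t\ge1)
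\end{equation}
forces $\cF_v$ to be uniquely ergodic. Let $\eps_g$ be the supremum of the $\eps$ for which this is true in genus $g$.

Trevi\~no \cite{Tr} proved that $\int_0^\infty\sys(X_t)^2\,dt=\infty$ implies unique ergodicity for translation surfaces, and Smith \cite{Sm} extended this to quadratic differentials. Thus $\eps=1$ is allowed. Frankel \cite{Fr} refined their criterion, replacing the systole by a quantity that measures how cheaply the surface can be cut in two. Chaika and Trevi\~no \cite{CT} proved unique ergodicity for translation surfaces on which $\limsup(-\log\sys(X_t))/\log t$ equals $1/2$. Their argument has some room to spare, depending on the genus, but they give no value for it. They also gave a nonergodic example of genus two where this $\limsup$ is $1$, which corresponds to $\eps=2$. They asked whether unique ergodicity can fail when it is less than $1$.

Our main results are the following.

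\begin{theorem}\label{thm:main}
Let $m=3$ if $g=2$, let $m=6$ if $g=3$, and let $m$ be any number greater than $3\cdot2^{g-2}+2$ if $g\ge4$. If \eqref{eq:slow} holds with $\eps=\frac m{m-1}$, then $\cF_v$ is uniquely ergodic.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $m=3$ if $g=2$, and let $m=2^{g-1}+2$ if $g\ge3$. There is a holomorphic quadratic differential of genus $g$ such that $\cF_v$ is minimal and not ergodic, and
$$d(t)\le\frac m{m-1}\,(\log t+\log\log t)+C\qquad(t\ge3).$$
There is also a translation surface of genus $2g-2$ with these properties.
\end{theorem}

Together they give
$$\eps_2=\frac32,\qquad \eps_3=\frac65,\qquad
\frac1{3\cdot2^{g-2}+1}\le\eps_g-1\le\frac1{2^{g-1}+1}\quad(g\ge4).$$
In particular, $1$ is the largest exponent that works in all genera at once, even for translation surfaces. The question of Chaika and Trevi\~no has a positive answer already in genus two, where the smallest possible value of their $\limsup$ is $3/4$. We do not determine the exact value of $\eps_g$ for $g\ge4$.

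In \S\ref{S:Bottle} we show that an invariant set is cut off from its complement by bottlenecks whose widths are square summable in time. In \S\ref{S:Windows} we show that topology limits how often a bottleneck can be renewed. Both theorems are restated for general rates in \S\ref{S:Rates}, where they become an exact Khinchin-type dichotomy in genus two and three. Theorem~\ref{thm:main} is proved in \S\ref{S:Slow}, and the examples are built in \S\ref{S:Examples}.

\section{Bottlenecks}\label{S:Bottle}
We identify $X_t$ with $X$, so that only the metric depends on $t$. Area is written $|\cdot|$. Let $\Sigma$ be the set of zeroes, let $\rho_t(p)$ be the distance from $p$ to $\Sigma$ in $X_t$, and put $K_t(r)=\{\rho_t\le r\}$. Then
\begin{equation}\label{eq:nest}
  K_{t'}(r)\subset K_t(e^{|t-t'|/2}r).
\end{equation}

The open disc of radius $\rho_t(p)$ about $p$ is flat, but it may only be immersed. We shall use the following observation. Let $j$ be an immersion of a convex plane set into $X_t\setminus\Sigma$ in natural coordinates. If $j(z)=j(z')$, then
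\begin{equation}\label{eq:transl}
  j(\zeta)=j(\zeta+z'-z)\quad\text{wherever both sides are defined.}
\end{equation}
Indeed, the local identification has the form $\zeta\mapsto\pm\zeta+c$, and it continues over a convex set. The minus sign would prevent $j$ from being injective near $(z+z')/2$.

\begin{lemma}\label{lem:basic}
There is $C_0=C_0(g)\ge4$ such that for all $t$ and $r$:
\begin{enumerate}
\item[(i)] $K_t(r)$ has area at most $C_0r^2$ and boundary of length at most $C_0r$;
\item[(ii)] $X\setminus K_t(r)$ has at most $C_0$ components, and the complement of any one of them has at most $C_0$ components;
\item[(iii)] the set $\{r\le\rho_t\le2r\}$ is covered by at most $C_0$ discs of radius $r/4$ centered in it.
\end{enumerate}
\end{lemma}
\begin{proof}
Every point $p$ is the endpoint of a segment of length $\rho_t(p)$ issuing from $\Sigma$, and the total cone angle is bounded in terms of $g$. This gives (i). Take two such segments with lengths in $[r,2r]$ that leave the same zero, and suppose their angles differ by at most $1/100$ and their lengths by at most $r/100$. The second then lies in the flat disc about the endpoint of the first, so the endpoints are within $r/4$. This gives (iii).

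From any point we may move away from a nearest zero until we reach the Voronoi graph of $\Sigma$. Since $\rho_t$ is convex on each edge, we may continue to a vertex without decreasing $\rho_t$. So each component $P$ of $X\setminus K_t(r)$ contains one of the boundedly many Voronoi vertices (see \cite{MS}). Each component of $X\setminus P$ contains a component of $K_t(r)$, and hence a zero. This gives (ii).
\end{proof}

The next result is close in spirit to the criteria of \cite{Tr,Sm,Fr}, which rest on Hodge theory. We need to keep track of the invariant set itself, and we give a direct proof.

\begin{proposition}\label{prop:bottle}
Suppose that $\cF_v$ is minimal and that $A$ is a measurable union of leaves. There are continuous functions $u_n:X\setminus\Sigma\to[0,1]$ and numbers $s_n>0$, for $n\ge1$, such that
\begin{enumerate}
\item[(a)] $u_n\to1_A$ in $L^1$;
\item[(b)] $u_n$ varies by at most $1/4$ on each component of $X\setminus K_n(s_n)$;
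\item[(c)] $\sum s_n^2<\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a smooth even probability density $\psi$ supported in $[-1,1]$. Constants in this proof depend only on $g$ and $\psi$. Writing $p+x$ for horizontal displacement in $X_0$, put
$$U(p,\sigma)=\int1_A(p+\sigma\xi)\,\psi(\xi)\,d\xi,\qquad
G=|\sigma\partial_xU|+|\sigma\partial_\sigma U|.$$
Both $\sigma\partial_xU$ and $\sigma\partial_\sigma U$ are given by the same formula as $U$, with $\psi$ replaced by a smooth kernel of mean zero. The spectral theorem, applied to the horizontal flow on the orientation double cover, therefore gives
\begin{equation}\label{eq:LP}
  \int_0^\infty\|G(\cdot,\sigma)\|_2^2\,\frac{d\sigma}\sigma<\infty.
\end{equation}
Let $E(\sigma)$ be the part of this integral taken over $[\sigma/2,2\sigma]$. Define
$$\sigma_n(p)=\tfrac1{10}e^{-n/2}\rho_n(p),\quad u_n(p)=U(p,\sigma_n(p)),\quad G_n(p)=G(p,\sigma_n(p)).$$

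Almost every $p$ lies on a dense leaf, which passes arbitrarily close to $\Sigma$. For such $p$ we have $\sigma_n(p)\to0$. Lebesgue differentiation along horizontal lines now gives (a). On a flat disc $1_A$ is a function of $x$ alone. Hence $u_n$ is locally Lipschitz, and in the metric of $X_n$
\begin{equation}\label{eq:grad}
  |\nabla u_n|\le CG_n/\rho_n.
\end{equation}

\textbf{Claim:} $E(\sigma_n(p))\ge c\,G_n(p)^5\rho_n(p)^2$.

Write $\theta=G_n(p)\le C$ and $\rho=\rho_n(p)$. Consider the immersed square of side $\rho$ centered at $p$ in $X_n$, and write $1_A=f(x)$ on it. Suppose some point has $k\ge2$ preimages in the square. There are no closed vertical leaves, so the preimages have distinct $x$-coordinates. By \eqref{eq:transl}, $f$ then has a period at most $\rho/(k-1)$. Integrating by parts against the kernels of mean zero gives $\theta\le C/(k-1)$. So the immersion is at most $C/\theta$ to one.

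Near the center of the square, $G$ depends only on $x$ and $\sigma$, and it is $C$-Lipschitz for the metric $(|dx|+|d\sigma|)/\sigma$. Thus $G\ge\theta/2$ on a rectangle of width $c\theta\rho$ and height $\rho$, for all $\sigma$ with $|\log(\sigma/\sigma_n(p))|\le c\theta$. The image of this rectangle has area at least $c\theta^2\rho^2$. The claim follows.

Suppose now that $u_n$ varies by more than $1/4$ on a component of $X\setminus K_n(s)$. The image of this component under $u_n$ is an interval. Cover the component by the discs of Lemma~\ref{lem:basic}(iii) for $r=2^ks$, $k\ge0$. By \eqref{eq:grad} we get $\sum_k\theta_k\ge c$, where $\theta_k$ is the supremum of $G_n$ on $\{2^{k-1}s\le\rho_n\le2^{k+2}s\}$. So $\theta_k\ge c2^{-k/5}$ for some $k$. By the claim there is a point $p$ with
\begin{equation}\label{eq:witness}
  s\le2\rho_n(p),\qquad s\,\rho_n(p)\le CE(\sigma_n(p)).
\end{equation}

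Let $s_n^*$ be the supremum of all such $s$, or $0$ if there are none. Then (b) holds with $s_n=s_n^*+2^{-n}$. Whenever $s_n^*>0$, choose $p_n$ satisfying \eqref{eq:witness} for some $s>s_n^*/2$.

For $j\in\Z$, let $E_j$ be the supremum of $E$ on $(2^{-j-1},2^{-j}]$. By \eqref{eq:LP}, $\sum E_j<\infty$. If $\sigma_n(p_n)$ lies in this interval, then $\rho_n(p_n)$ is comparable to $e^{n/2}2^{-j}$. By \eqref{eq:witness}, the sum of $(s_n^*)^2$ over these $n$ is at most
$$C\sum_n\min\bigl(e^n4^{-j},\,E_j^2e^{-n}4^j\bigr)\le CE_j.$$
Summing over $j$ gives (c).
\end{proof}

\section{Windows}\label{S:Windows}
A short curve cannot stay short for long, and the curves that replace it fill a larger subsurface. This principle goes back to \cite{KMS} and is the basis of \cite{CT}. Here we apply it separately on the two sides of a bottleneck, and we measure progress by Euler characteristic.

For an essential closed curve or a saddle connection $\alpha$, let $h(\alpha)$ and $v(\alpha)$ be the horizontal and vertical variations of its geodesic representative in $X_0$. Its length in $X_t$ lies between $\max(e^{t/2}h,e^{-t/2}v)$ and $e^{t/2}h+e^{-t/2}v$. Put $t_\alpha=\log(v/h)$. Then the length is at least
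\begin{equation}\label{eq:V}
  \sqrt{h(\alpha)v(\alpha)}\;e^{|t-t_\alpha|/2}.
\end{equation}

Fix a measurable set $A$ with $0<|A|<1$, and let $B=X\setminus A$. Put $\kappa=\min(|A|,|B|)/4C_0$, and fix $R>0$ with $C_0^3R^2\le\kappa/4$ and $C_0R\le1$. For $r\le R$, a component $P$ of $X\setminus K_t(r)$ is \emph{$A$-heavy} if $|P\cap A|\ge\kappa$. We define $B$-heavy in the same way.

A component $P$ is the interior of a compact surface whose boundary curves run along $\partial K_t(r)$. In topological statements we push these curves slightly into $P$. By the isoperimetric inequality in nonpositive curvature, the discs that they bound have total area at most $(C_0R)^2\le\kappa/4$. So a heavy component lies in no such disc. For heavy $P$, let $\hat P$ be the union of $P$ with those complementary components that are discs. The boundary curves of $\hat P$ are essential, and we set
$$e(P)=-\chi(\hat P)\ge0.$$

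In the rest of this section we are given an interval $\cT$ of times and numbers $0<\eta\le s<R$ with two properties.
\begin{enumerate}
\item[(H1)] If $t\in\cT$ and $s\le r\le R$, then every $A$-heavy component $P$ of $X\setminus K_t(r)$ has $|P\cap B|\le\kappa/5$. The same holds with $A$ and $B$ exchanged.
\item[(H2)] Every essential curve that has length at most $1$ at some time in $\cT$ satisfies $hv\ge\eta^2$.
\end{enumerate}
Note that (H1) gives $|\hat P\cap B|<\kappa$. We put
$$\Delta=4\log(3C_0s/\eta),\qquad\Lambda=4\log(3C_0R/\eta).$$

\begin{lemma}\label{lem:thick}
Every $t\in\cT$ is at distance less than $\Lambda/2$ from a time $t_0$ at which $X\setminus K_{t_0}(R)$ has an $A$-heavy component with $e\ge1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}, some component $P$ of $X\setminus K_t(R)$ has $|P\cap A|\ge2\kappa$. If $e(P)\ge1$ we are done, so assume that $\hat P$ is an annulus with core $\gamma$.

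In the universal cover, the displacement function of the deck transformation of $\gamma$ is convex. It is at most $C_0R$ on the lifts of the two boundary curves of $\hat P$, and hence on the strip between them. So every $p\in P$ is the base point of a geodesic loop homotopic to $\gamma$ of length at most $C_0R$. If $\rho_t(p)>C_0R$, this loop closes up smoothly by \eqref{eq:transl}. Thus all of $P$, except for an area of at most $C_0^3R^2$, lies in the maximal flat cylinder $\cC$ with core $\gamma$.

Let $t_-<t<t_+$ be the times when $\gamma$ has length $2C_0R$. By (H2) and \eqref{eq:V} we have $t_+-t_-<\Lambda$. Let $t_0$ be whichever of $t_\pm$ is nearer to $t$. In $X_{t_0}$, remove the $R$-neighborhood of $\partial\cC$ from $\cC$. This costs an area of at most $4C_0R^2$, so what remains lies in an $A$-heavy component $P'$ of $X\setminus K_{t_0}(R)$. This component contains $\gamma$, which is too long to be homotopic to one of its boundary curves. Hence $\hat P'$ is not an annulus.
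\end{proof}

For a nonempty interval $J\subset\cT$ with midpoint $t$, possibly a single point, put
$$K_J=K_t(se^{|J|/4}).$$
By \eqref{eq:nest}, $J'\subset J$ implies $K_{J'}\subset K_J$. So a component $P$ of $X\setminus K_J$ lies in a component $P_{J'}$ of $X\setminus K_{J'}$.

\begin{lemma}\label{lem:split}
Let $|J|\le\Lambda-\Delta$, and let $P$ be an $A$-heavy component of $X\setminus K_J$. Then $e(P_{J'})\ge e(P)$ for all intervals $J'\subset J$. Moreover, there is a time $\tau$ such that the inequality is strict whenever $J'$ is at distance at least $\Delta/2$ from $\tau$.
\end{lemma}
\begin{proof}
The bound on $|J|$ says that $se^{|J|/4}\le R$. Write $P'=P_{J'}$. We have $\hat P\subset\hat P'$, and no component of the difference is a disc. So $e(P')\ge e(P)$, with equality only if all these components are annuli.

By Lemma~\ref{lem:basic}(ii) and (H1), some component $Z$ of $X\setminus\hat P$ has $|Z\cap B|\ge\kappa$. Let $\alpha$ be a boundary curve of $Z$, and put $\tau=t_\alpha$. Suppose that $e(P')=e(P)$, and consider the annulus of $\hat P'\setminus\hat P$ adjacent to $\alpha$. If its other boundary curve were also on $\hat P$, this annulus would be $Z$, contradicting $|\hat P'\cap B|<\kappa$. Hence $\alpha$ is homotopic to a boundary curve of $P'$. At the midpoint $t'$ of $J'$, (H2) and \eqref{eq:V} give
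$$\eta\,e^{|t'-\tau|/2}\le C_0se^{|J'|/4}.$$
Therefore $|t'-\tau|-|J'|/2<\Delta/2$.
\end{proof}

\begin{definition}\label{def:tiling}
A \emph{window} is a closed interval of length $\Lambda$, cut into $N$ consecutive closed intervals called \emph{tiles}, which may be degenerate. The \emph{free part} $Q^\circ$ of a tile $Q$ consists of its points at distance more than $\Delta/2$ from both of its ends. Each tile comes with a \emph{core} $Q^*\subset Q^\circ$, a possibly empty interval of length at most $\Delta$.

A \emph{double tiling} of an interval $I$ consists of two finite families of windows, of colors $A$ and $B$, each of which covers $I$. We require that
\begin{equation}\label{eq:cores}
  Q_1^\circ\cap Q_2^\circ\subset Q_1^*\cap Q_2^*
\end{equation}
whenever $Q_1$ and $Q_2$ are tiles of opposite colors.
\end{definition}

\begin{proposition}\label{prop:tiling}
Every compact interval whose $\Lambda$-neighborhood lies in $\cT$ has a double tiling with $N=2^{g-2}$.
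\end{proposition}
\begin{proof}
Cover the interval by finitely many intervals $W$ of length $\Lambda$, centered at times $t_0$ given by Lemma~\ref{lem:thick}. These will be the windows of color $A$.

Regard $W$ at first as a single tile. Then $K_{W^\circ}=K_{t_0}(R)$, and the complement of this set has an $A$-heavy component $P$ with $e(P)\ge1$. For $J\subset W^\circ$, write $e(J)=e(P_J)$.

Given a tile $Q$, apply Lemma~\ref{lem:split} to $Q^\circ$ and $P_{Q^\circ}$, and cut $Q$ in two at its point nearest to $\tau$. If $Q^\circ$ is empty, cut anywhere. On the free part of each new tile, if it is nonempty, $e$ exceeds $e(Q^\circ)$. After $g-2$ rounds there are $2^{g-2}$ tiles, and $e(Q^\circ)\ge g-1$ whenever $Q^\circ$ is nonempty. Apply the lemma once more, and let $Q^*$ be the set of points of $Q^\circ$ within $\Delta/2$ of $\tau$. Then $e(\{t\})\ge g-1$ for $t\in Q^\circ$, and $e(\{t\})\ge g$ for $t\in Q^\circ\setminus Q^*$. The windows of color $B$ are built in the same way.

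Let $t$ lie in the free parts of two tiles of opposite colors. We obtain an $A$-heavy component $P$ and a $B$-heavy component $P'$ of $X\setminus K_t(s)$. They are distinct by (H1). Neither lies in a complementary disc of the other, so $\hat P$ and $\hat P'$ are disjoint. Hence $e(P)+e(P')\le2g-2$, which forces $t$ to lie in both cores.
\end{proof}

\section{Rates of divergence}\label{S:Rates}
By a \emph{gauge} we mean a positive decreasing function $\phi$, defined for large $t$, such that $\phi(\lambda t)/\phi(t)\to1/\lambda$ as $t\to\infty$ for every $\lambda>0$. A gauge satisfies $\log\phi(t)\sim-\log t$. By monotonicity and a change of variables, the three quantities
\begin{equation}\label{eq:series}
  \int^\infty\frac{\phi(t)}{\log t}\,dt,\qquad
  \sum_k\frac{2^k\phi(2^k)}k,\qquad
  \sum_T\phi(T\log T)
\end{equation}
are all finite or all infinite. We call $\phi$ \emph{convergent} or \emph{divergent} accordingly.

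\begin{theorem}\label{thm:div}
Let $m$ be as in Theorem~\ref{thm:main}, and let $\phi$ be a divergent gauge. If $\sys(X_t)^2\ge c\,\phi(t)^{m/(m-1)}$ for some $c>0$ and all large $t$, then $\cF_v$ is uniquely ergodic.
\end{theorem}

\begin{theorem}\label{thm:conv}
Let $m$ be as in Theorem~\ref{thm:sharp}, and let $\phi$ be a convergent gauge. There are a holomorphic quadratic differential of genus $g$ and a translation surface of genus $2g-2$, each of which has a minimal nonergodic vertical foliation and satisfies $\ell(X_t)^2\ge c\,\phi(t)^{m/(m-1)}$ for some $c>0$ and all large $t$.
\end{theorem}

Theorems~\ref{thm:main} and \ref{thm:sharp} are the cases $\phi(t)=1/t$ and $\phi(t)=1/(t\log t)$. In genus two and three the two values of $m$ agree. In these genera, a lower bound of the above form on $\ell$ or on $\sys$ forces unique ergodicity if and only if $\phi$ is divergent.

\section{Slow divergence}\label{S:Slow}
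We first show that in a long double tiling the windows cannot be too long compared with $\Delta$.

\begin{lemma}\label{lem:count}
Let $N=2^{g-2}$, and let $m$ be as in Theorem~\ref{thm:main}. There is $L=L(g,m)$ such that if an interval $I$ of length $L\Lambda$ has a double tiling, then $\Lambda\le m\Delta$.
\end{lemma}
\begin{proof}
Rescale so that $\Delta=1$. We begin with three facts about a tile $Q\subset I$. The word \emph{opposite} refers to color.

(a) \emph{We have $|Q|\le2N+1$.} Assume $Q^\circ$ is nonempty. By \eqref{eq:cores}, a point of $Q^\circ\setminus Q^*$ is not free in any opposite window containing it. The non-free points of a window have measure at most $N$. If no single opposite window contains $Q^\circ$, then two of them cover it. Each of the two has one end in $Q^\circ$, and its other end is at distance more than $1$ from $Q^\circ$ because $|Q^\circ|\le\Lambda-1$. So each has non-free points of measure at most $N-\frac12$ in $Q^\circ$. In either case $|Q^\circ|\le1+(2N-1)$.

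(b) \emph{If $|Q|>4$, then $Q$ meets an opposite tile of length at most $1$.} Indeed, $Q^\circ\setminus Q^*$ contains an interval of length greater than $1$. An opposite tile containing its midpoint has empty free part, since otherwise that free part would meet the interval.

(c) \emph{If $|Q|>3$, then $Q$ meets an opposite tile of length at most $2$.} If $Q^\circ\setminus Q^*$ contains an interval of length greater than $1$, argue as in (b). If not, it has two nonempty components, one on each side of $Q^*$. Any opposite free part that meets $Q^\circ$ is then contained in $Q^*$. The opposite tile containing the midpoint of $Q^\circ$ has a free part that is empty or meets $Q^\circ$. So that tile has length at most $2$.

For $N\le2$ we take $L=8$ and start from a window containing the midpoint of $I$. All the tiles used then lie in $I$. If $N=1$, (a) gives $\Lambda\le3$. Suppose that $N=2$ and $\Lambda>6$. Some tile is longer than $3$. By (c) there is a tile of length at most $2$, and the other tile of its window is longer than $4$. By (b) there is a tile of length at most $1$, and the other tile of its window is longer than $5$. This contradicts (a).

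For general $N$ we average. Discard windows until each family is a minimal cover of $I$, and let $n\ge2L$ be the total number remaining. Each $t\in I$ lies in $w_A(t)$ windows of color $A$ and $w_B(t)$ windows of color $B$, where $w_A,w_B\in\{1,2\}$. For a window $W$ and $t\in W\cap I$, define
$$\theta_W(t)=\begin{cases}
2/3&\text{if $w_A(t)=w_B(t)$,}\\
1/2&\text{if the color of $W$ has the larger multiplicity at $t$,}\\
1&\text{if it has the smaller multiplicity at $t$.}
\end{cases}$$
Extend $\theta_W$ by constants to the rest of $W$. Let $f_W$ equal $\theta_W$ at the non-free points of $W$, equal $1-\theta_W$ on the cores, and vanish elsewhere. We claim that
\begin{equation}\label{eq:pointwise}
  \sum_Wf_W\ge\frac{w_A+w_B}3\quad\text{on $I$.}
\end{equation}
If the multiplicities are equal, pair the windows through $t$ by opposite colors. By \eqref{eq:cores} each pair contributes at least $2/3$. Suppose the multiplicities differ. If $t$ is not free in the lone window, that window contributes $1$. Otherwise $t$ is non-free or in a core for each of the other two, and each of them contributes $1/2$. This proves \eqref{eq:pointwise}.

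On a tile with nonempty core, the integral of $f_W$ is at most
$$\tfrac12\theta_W(t_1)+\bigl(1-\theta_W(t_2)\bigr)+\tfrac12\theta_W(t_3)$$
for some points $t_1\le t_2\le t_3$ of the tile. On any other tile it is at most $1$. Hence $\int f_W$ is at most $N$ plus half the total variation of $\theta_W$.

When a window begins or ends, the weights of the other windows through that point jump. The jumps total $\frac16+\frac13$ if the opposite color has multiplicity one there, and $\frac13+\frac16+\frac16$ if it has multiplicity two. (Coincident endpoints are treated one at a time, beginnings first.) So the variations of all the $\theta_W$ add up to at most $4n/3$. At most eight windows protrude from $I$. Integrating \eqref{eq:pointwise} therefore gives
$$\tfrac13(n-8)\Lambda\le(N+\tfrac23)\,n.$$
Since $m>3N+2$ when $g\ge4$, we get $\Lambda\le m$ once $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
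If $\cF_v$ were not minimal, there would be an essential vertical closed curve \cite{St}, and the systole would decay exponentially. So $\cF_v$ is minimal. Suppose that it is not uniquely ergodic. As usual, transverse measures give no mass to singular leaves.

We first reduce to the case where area is not ergodic, by a device from \cite{Tr,Sm} which is credited in \cite{Tr} to Chaika. Let $\nu$ be a transverse invariant measure not proportional to $|dx|$. The pair $(|dx|+\nu,|dy|)$ defines a new quadratic differential with the same leaves, whose area is not ergodic. For every curve, $v$ is unchanged and $h$ does not decrease. So the hypothesis on the systole persists with a different $c$. After normalizing area, we may therefore assume that there is a union of leaves $A$ with $0<|A|<1$. Take $u_n$ and $s_n$ from Proposition~\ref{prop:bottle}, and $\kappa$ and $R$ from \S\ref{S:Windows}.

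Let $\delta>0$, and let $L$ be given by Lemma~\ref{lem:count}. There are arbitrarily large $T$ and intervals $\cT\subset[T,2T]$ of length $4(L+2)\log T$ such that
$$s_n^2\le\delta\phi(T)\quad\text{for all integers $n$ within distance $1$ of $\cT$.}$$
Otherwise we would have $\sum_{T\le n\le2T}s_n^2\ge c'T\phi(T)/\log T$ for all large $T$. Taking $T=2^k$ and using \eqref{eq:series} would contradict $\sum s_n^2<\infty$.

Put $\eps=m/(m-1)$ and
$$s=2\sqrt{\delta\phi(T)},\qquad\eta=c_1\phi(T)^{\eps/2}.$$
Here $c_1$ is independent of $\delta$ and $T$, and is chosen so that $\sys(X_t)\ge2\eta$ on $[T/2,3T]$. For large $T$ we have $\eta\le s<R$.

We check (H1). Let $t\in\cT$, let $r\ge s$, and let $n$ be an integer with $|t-n|\le1$. By \eqref{eq:nest}, $u_n$ varies by at most $1/4$ on each component $P$ of $X\setminus K_t(r)$. For large $T$ we have $\|u_n-1_A\|_1\le\kappa/8$. If $P$ is $A$-heavy, it follows that $\sup_Pu_n\ge7/8$. Hence $u_n\ge5/8$ on $P$, and $|P\cap B|\le\kappa/5$. The argument for $B$ is symmetric.

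We check (H2). Let $\alpha$ have length at most $1$ at a time in $\cT$. Then $t_\alpha\in[T/2,3T]$, for otherwise its length at time $T/2$ or $3T$ would be at most $2e^{-T/4}<\eta$. Its length at time $t_\alpha$ is at most $2\sqrt{hv}$, so $hv\ge\eta^2$.

With error terms independent of $\delta$ and $T$, we have
$$\Lambda=2\eps\log\frac1{\phi(T)}+O(1),\qquad
\Delta=2(\eps-1)\log\frac1{\phi(T)}+2\log\delta+O(1).$$
Since $\eps\le3/2$, we have $\Lambda\le4\log T$ for large $T$. So Proposition~\ref{prop:tiling} provides a double tiling of an interval of length $L\Lambda$, and Lemma~\ref{lem:count} gives $\Lambda\le m\Delta$. But $m(\eps-1)=\eps$, so
$$\Lambda-m\Delta=2m\log(1/\delta)+O(1).$$
This is positive if $\delta$ was chosen small enough, a contradiction.
\end{proof}

\section{Nonergodic foliations}\label{S:Examples}
We now prove Theorem~\ref{thm:conv}. The surfaces are built from parallelograms and changed by twists, in the manner of Penner's construction \cite{Pe}. Our moves are compositions of the staircase moves of Delecroix and Ulcigrai \cite{DU}. Nonergodicity will come from the summable exchange of area, as in Masur and Smillie \cite{MS}.

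\textbf{The surfaces.}
Put $n=g-1$. Start from a path with vertices $w_{-n},\dots,w_n$. Attach two leaves to $w_k$ if $0<|k|<n$, and one leaf if $|k|=n$. The leaves at $w_k$ always carry the same data, and each is denoted $z_k$. Order the edges at each vertex cyclically, so that two leaf edges are never consecutive. For $k>0$ we call $w_{k-1}$ the \emph{inner} and $w_{k+1}$ the \emph{outer} neighbor of $w_k$, and symmetrically for $k<0$.

Given positive numbers $x(u),y(u)$ for each vertex $u$ of this tree, put $\vec u=(\pm x(u),y(u))$, with opposite signs at adjacent vertices. For each edge $uu'$ take the parallelogram spanned by $\vec u$ and $\vec u\,'$. Its area is $x(u)y(u')+x(u')y(u)$. For each $u$, glue the parallelograms of the edges at $u$ in cyclic order along their sides parallel to $\vec u$, forming an annulus $\cC_u$. The result is a translation surface $Y$.

There is an involution $\iota$ of $Y$ with derivative $-1$. It exchanges the two parallelograms of each pair of leaves and rotates every other parallelogram about its center. The quotient $S=Y/\iota$ is a chain of the following pieces:
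\begin{itemize}
\item a disc with two simple poles at each end;
\item a cylinder for each pair of leaves;
\item a bigon with one simple pole and total corner angle $\pi$ for each edge of the path.
\end{itemize}
Each boundary loop of a disc or cylinder has a single vertex, of angle $\pi$. So the two central bigons give one point of angle $4\pi$, and each of the other bigons gives one point of angle $3\pi$. Thus $S$ is a sphere with $2g+2$ simple poles, $2g-4$ simple zeroes and one double zero.

The surface $Y$ is the orientation cover of $S$, and it has genus $2g-2$. Let $X$ be the double cover of $S$ branched at the poles. It has genus $g$ and carries a holomorphic quadratic differential. Every saddle connection of $X$ has the same $h$ and $v$ as some saddle connection of $Y$. An $\iota$-invariant union of leaves in $Y$ gives a union of leaves in $X$ of the same relative area. It therefore suffices to work with $Y$.

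\textbf{Moves.}
A \emph{move at $u$ of multiplicity $\nu\ge1$} replaces the data $u^-$ at the vertex $u$ by positive data $u^+$, where
\begin{equation}\label{eq:move}
  x(u^-)=x(u^+)+\nu\sum_{u'\sim u}x(u'),\qquad
  y(u^+)=y(u^-)+\nu\sum_{u'\sim u}y(u').
\end{equation}

\begin{lemma}\label{lem:move}
A move at $u$ recuts the annulus $\cC_u$ and does not change $Y$. Let $\gamma$ be a saddle connection leaving the bottom corner of a parallelogram of $\cC_u$ in a direction between $\vec u^{\,-}$ and $\vec u^{\,+}$. Then $v(\gamma)\ge y(u^-)$ and
$$h(\gamma)v(\gamma)\ge\delta\min\bigl(x(u^-)y(u^-),\,x(u^+)y(u^+)\bigr)$$
in each of the following cases:
\begin{enumerate}
\item[(i)] $u$ is a leaf and $\delta=1$;
\item[(ii)] some neighbor $u'$ has $x(u')\ge\delta x(u^-)$ and $y(u')\ge\delta y(u^+)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say $\vec u^{\,\pm}$ lie in the first quadrant. The universal cover of $\cC_u$ is the strip between a periodic broken line $\Gamma$, whose steps $\vec u\,'$ point into the second quadrant, and its translate $\Gamma+\vec u^{\,-}=\Gamma+\vec u^{\,+}$. Cutting the strip along $\vec u^{\,+}$ instead of $\vec u^{\,-}$ gives the new parallelograms. They have the same sides on $\partial\cC_u$ as the old ones. This proves the first assertion.

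Place the initial point of $\gamma$ at the origin. Since $\Gamma$ misses the open first quadrant, $\gamma$ must reach the arc of the upper boundary that runs from $\vec u^{\,-}$ to $\vec u^{\,+}$. On each straight piece of this arc $x$ decreases and $y$ increases, so $xy$ is concave. It is thus enough to bound $xy$ at the ends and corners of the arc. In case (i) the arc is straight. In case (ii), fix a step $\vec u\,'$ of the arc. The corners before it have $x\ge x(u')$ and $y\ge y(u^-)$, and the corners after it have $x\ge x(u^+)$ and $y\ge y(u')$.
\end{proof}

Paired leaves will always be moved together, so the recutting commutes with $\iota$.

\textbf{The schedule.}
We label the successive data at each vertex by intervals with integer endpoints. For $k\ge0$ the labels of $w_k$, in increasing order, are as follows.
$$\begin{array}{ll}
w_0:&[T,T]\ \text{ for $T$ odd};\\
w_1:&[T-1,T+1]\ \text{ for $T\equiv0$, and }\ [T,T]\ \text{ for $T\equiv2\pmod4$};\\
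w_k,\ k\ge2:&[T-1,T+1]\ \text{ for $T\equiv0\pmod{2^k}$}.
\end{array}$$
The labels of $w_{-k}$ are those of $w_k$ shifted by $2$. The convex hull of two consecutive labels of $w_k$ is called a \emph{box} of $w_k$. All boxes of $w_{\pm k}$ have the same length $\mu_k$, where
$$\mu_0=2,\qquad\mu_1=3,\qquad\mu_k=2^k+2\quad(k\ge2).$$
Note that $\mu_n=m$. The labels of $z_k$ are the boxes of $w_k$.

Moves take place at \emph{stages} in $\frac12\Z$. The vertex $w_k$ passes from one label to the next, with multiplicity one, at the midpoint of their box. The leaf $z_k$ passes from one box to the next at the midpoint of their intersection. For example, $w_0$ moves at the even integers, $w_1$ at $4j\pm\frac12$, and $w_{-1}$ at $4j+2\pm\frac12$. Adjacent vertices never move at the same stage, and nothing moves at an odd stage. The following properties are read off from the table.
\begin{enumerate}
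\item[(P1)] At every move, both endpoints of the label strictly increase.
\item[(P2)] When $w_k$, $k\ne0$, moves with box $\beta$, the label of $z_k$ is $\beta$ and the label of the inner neighbor lies in the interior of $\beta$. The label of the outer neighbor, if there is one, lies in $\beta$ and contains exactly one endpoint of $\beta$. At successive moves this is alternately the right and the left endpoint.
\item[(P3)] When $w_0$ moves with box $\beta$, one neighbor has label $\beta$ and the other has as its label the midpoint of $\beta$.
\item[(P4)] When $z_k$ moves from $[a^-,b]$ to $[a,b^+]$, the label of $w_k$ is $[a,b]$, and $b^+-b=a-a^-$.
\end{enumerate}

For an edge whose ends have labels $[a,b]$ and $[a',b']$, call $\max(b'-a,b-a')$ its \emph{span}. An edge $w_kz_k$ has span $\mu_{|k|}$. The edge from $w_k$ to an outer neighbor (either neighbor, if $k=0$) has span at most $\mu_{|k|}$. Indeed, $w_k$ moves between any two moves of that neighbor, so the two labels always lie in a common box of $w_k$. Finally, at an odd stage $T$ the labels of $w_0$ and its neighbors are the points $T$ and $T\pm1$. To summarize:
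\begin{enumerate}
\item[(P5)] The two end edges $w_{\pm n}z_{\pm n}$ have span $m$, and all other edges have span at most $m-1$. At odd stages the two edges at $w_0$ have span $1$.
\end{enumerate}

\textbf{The sizes.}
For large integers $T$ put $\lambda_T=\phi(T\log T)^{-1/(m-1)}$. Then
$$\lambda_T\to\infty,\qquad\lambda_{T+1}/\lambda_T\to1,\qquad\sum\lambda_T^{1-m}<\infty.$$
Choose $D(T)>0$ with $D(T)/D(T-1)=\lambda_T$. Then $\log D(T)$ is comparable to $T\log T$. For data with label $[a,b]$, write
$$\tx=x\,D(a+m),\qquad\ty=y/D(b).$$
If these normalized values are bounded above, an edge of span $l$ at a stage near $T$ has a parallelogram of area $O(\lambda_T^{l-m})$. If they are also bounded below, the area is comparable to $\lambda_T^{l-m}$.

Let $Y^0_T$ be the union, at stage $T$, of the two parallelograms of the edges at $w_0$. Let $Y_T^+$ and $Y_T^-$ be the unions of the remaining parallelograms on the positive and negative sides of the tree. The set $Y^\pm_T$ changes only when $w_{\pm1}$ moves. Between two consecutive odd stages only one of $w_{\pm1}$ moves. So throughout such a period one of the sets $Y^\pm$ is constant, and so is the union of the other with $Y^0$. For odd $T$ and $T\le T'\le T+2$ this gives
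\begin{equation}\label{eq:exchange}
  |Y_T^\pm\,\triangle\,Y_{T'}^\pm|\le|Y_T^0|+|Y_{T'}^0|.
\end{equation}

\begin{proposition}\label{prop:sizes}
Let $T_0$ be a sufficiently large odd integer. There are multiplicities for the moves at the leaves, and data satisfying \eqref{eq:move} at all stages after $T_0$, such that all the values $\tx$ and $\ty$ lie between two positive constants. Moreover, the areas $|Y_T^\pm|$ are bounded away from zero.
\end{proposition}
\begin{proof}
Constants below depend only on $g$, and $o(1)$ denotes a quantity that tends to zero uniformly as $T_0\to\infty$. By (P1)--(P4), the equations \eqref{eq:move} for $y$ become
\begin{align}
\ty(w_k^+)&=c_k\,\ty(z_k)+\xi\,\ty(\text{outer})+o(1)\bigl(\ty(w_k^-)+\ty(\text{inner})\bigr)\quad(k\ne0),\label{eq:w}\\
\ty(w_0^+)&=\ty(w_{\pm1})+o(1)\bigl(\ty(w_0^-)+\ty(w_{\mp1})\bigr),\label{eq:w0}\\
\ty(z_k^+)&=\theta\,\ty(w_k)+o(1)\,\ty(z_k^-).\label{eq:z}
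\end{align}
All coefficients are nonnegative. Here $c_k\in\{1,2\}$ is the number of leaves at $w_k$, and $\xi$ is alternately $1$ and $o(1)$. The outer term is absent if $|k|=n$. In the notation of (P4), $\theta=\nu D(b)/D(b^+)$. The values $\tx$ satisfy equations of the same form, with the roles of $u^+$ and $u^-$ exchanged and with $\theta$ replaced by $(1+o(1))\theta$.

\emph{Heights.} At stage $T_0$, put $\ty=1/5$ at the leaves $z_k$ with $|k|<n$, and $\ty=1$ at all other vertices. For a move at $z_k$ choose
$$\nu=\left\lceil\frac{D(b^+)}{6D(b)}\right\rceil\ \text{ if }|k|<n,\qquad
\nu=\left\lceil\frac{D(b^+)}{y(w_k)}\right\rceil\ \text{ if }|k|=n.$$
In the first case $\theta=\frac16+o(1)$. In the second, $\theta\,\ty(w_k)=1+o(1)$ and this quantity is at least $1$. Induction on the stage gives $1\le\ty(z_{\pm n})\le2$ and $1\le\ty(w_{\pm n})\le3$, together with
\begin{equation}\label{eq:upper}
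  \ty(w_k)\le2^{n-|k|}M,\qquad\ty(z_k)\le\tfrac15\,2^{n-|k|}M\qquad(|k|<n)
\end{equation}
for $M=3$. The induction closes because $\frac16<\frac15$ and $\frac25+\frac12<1$. It follows that $\frac13\le\theta\le2$ at the two end leaves.

For lower bounds we work inward from the ends. Let $0<|k|<n$. By \eqref{eq:w}, every second value of $\ty(w_k)$ is at least a value of $\ty$ at the outer neighbor. By \eqref{eq:w} and \eqref{eq:z}, each value after the first move is at least a fixed multiple of its predecessor. So $\ty(w_k)$ is bounded below. Then \eqref{eq:z} and \eqref{eq:w0} bound $\ty(z_k)$ and $\ty(w_0)$ from below.

\emph{Widths.} Fix an odd $T_1>T_0$. At stage $T_1$, put $\tx=1$ on the path and $\tx=1/5$ at the leaves. Solve \eqref{eq:move} backward to stage $T_0$. All values are positive, so we obtain a surface and a finite sequence of moves on it. By (P5), at stage $T_1$ the total area and both areas $|Y^\pm_{T_1}|$ are comparable to $1$.

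Just before $u=w_{\pm n}$ moves, it has a label $[a,b]$ with $b<a+m$, and its leaf $z$ has label $[a,a+m]$. The end parallelogram then has area
\begin{equation}\label{eq:end}
  \tx(u)\,\ty(z)+o(1)\,\tx(z)\,\ty(u).
\end{equation}
This is at most the total area, which does not depend on the stage. So $\tx(w_{\pm n})\le M$ for a constant $M\ge1$. Backward induction now gives $\tx(z_{\pm n})\le3M$, and also \eqref{eq:upper} for $\tx$.

By (P5), all parallelograms other than the two end ones have area $o(1)$, and $|Y_T^0|\le C\lambda_T^{1-m}$ for odd $T$. Since $\sum_{T\ge T_0}\lambda_T^{1-m}=o(1)$, \eqref{eq:exchange} shows that $|Y^\pm_T|=|Y^\pm_{T_1}|+o(1)$ at every stage $T$. So both end parallelograms always have area bounded below, and \eqref{eq:end} gives $\tx(w_{\pm n})\ge c$. The remaining lower bounds follow by working inward, as for the heights.

None of these bounds depends on $T_1$. We let $T_1\to\infty$ and pass to a diagonal subsequence.
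\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Let $Y$ be the surface given by Proposition~\ref{prop:sizes}. Normalizing its area affects only constants. At every vertex, $x\to0$ and $y\to\infty$ along the sequence of moves.

\emph{Minimality.} Each upward vertical ray from a zero starts at the bottom corner of a parallelogram. At all later stages it starts at the bottom corner of the parallelogram of the same edge. Since $y\to\infty$, the ray never meets a zero. So there is no vertical saddle connection in $Y$ or in $X$, and both vertical foliations are minimal \cite{St}.

\emph{Nonergodicity.} By \eqref{eq:exchange} and (P5), the sum of $|Y_T^+\triangle Y^+_{T+2}|$ over odd $T$ is finite. Hence the sets $Y_T^+$ converge in measure to an $\iota$-invariant set $A$. Both $A$ and its complement have positive area. The boundary of $Y_T^+$ consists of two sides parallel to $\vec w_1$. So the vertical flow for a time $\tau$ changes $Y_T^+$ by an area of at most $2|\tau|\,x(w_1)$, which tends to zero. Thus $A$ is invariant.

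\emph{The rate.} Let $\gamma$ be a saddle connection, oriented so that it does not point downward. It leaves its initial point within an angle $\pi/2$ of an upward vertical ray. Consider the parallelograms in which this ray starts. If $\gamma$ starts outside the one at stage $T_0$, then $h(\gamma)\ge c\,v(\gamma)$. In that case its length is bounded below for all $t\ge0$, uniformly in $\gamma$.

Otherwise, since the sides of these parallelograms tend to the vertical, $\gamma$ lies between $\vec u^{\,-}$ and $\vec u^{\,+}$ for some move, at a stage near some integer $T$. Data with label $[a,b]$ at this stage have $xy$ comparable to $\lambda_T^{b-a-m}\ge\lambda_T^{-m}$. If $u$ is not a leaf, then by (P2) and (P3) some neighbor is labelled by the box of the move. That neighbor satisfies condition (ii) of Lemma~\ref{lem:move} with a fixed $\delta>0$. So in all cases the lemma gives
$$h(\gamma)v(\gamma)\ge c\lambda_T^{-m}=c\,\phi(T\log T)^{m/(m-1)},\qquad v(\gamma)\ge c\,D(T-C).$$

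Suppose that $\gamma$ has length at most $1$ at a large time $t$. Then $v(\gamma)\le e^{t/2}$, and so $T\log T\le Ct$. By \eqref{eq:V}, the square of its length is at least
$$h(\gamma)v(\gamma)\ge c\,\phi(Ct)^{m/(m-1)}\ge c'\phi(t)^{m/(m-1)}.$$
This is the required bound for $Y$, and hence for $X$.
\end{proof}

\end{document}
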